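\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}

\title{Tight Adaptivity Bounds for Submodular\\ $p$-Superseparable Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many rounds of parallel value queries are needed to maximize a monotone submodular function on $n$ elements under a cardinality constraint $k$ (SMCC). For $p$-superseparable functions, Cervenjak, Gan and Wirth obtained an expected $(1-\frac1e-\eps)$-approximation in $O(\eps^{-2}\log(pk/\eps))$ rounds. We prove that the optimal number of rounds is
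\[
\Theta\left(\frac{\log p}{\sqrt{\eps}\,\log\log p}\right)
\]
whenever $(\log p)^{-c}\le\eps\le\frac12$, for any fixed $c<2$. Every monotone function is $n$-superseparable, so the same formula with $p=n$ gives the adaptive complexity of general SMCC. This closes the gap between the $\Omega(\log n/\log\log n)$ lower bound of Balkanski and Singer and the known $O(\eps^{-2}\log n)$ upper bounds, and it also determines the dependence on $\eps$ in this range. For all $\eps$ and any fixed $\nu>0$, our algorithm needs only $O(\eps^{-1-\nu})$ additional rounds. It makes $O(n/\sqrt\eps)$ expected queries, and it does not need to know $p$.
\end{abstract}

\section{Introduction}

Submodular functions model diminishing returns, and they serve as objectives in coverage, data summarization and influence maximization. In SMCC we have a value oracle for a non-negative, monotone, submodular function $f$ on a ground set $\cN$ of size $n$. The task is to find a set of at most $k$ elements with the largest value. The greedy algorithm achieves the ratio $1-1/e$~\cite{NWF78}, which is optimal with polynomially many queries~\cite{NW78}, but it takes $k$ sequential steps.

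\paragraph{The Adaptive Complexity Model.}
In the model of Balkanski and Singer~\cite{BS18}, queries are issued in \emph{rounds}. A round contains polynomially many queries, which may depend only on the answers from earlier rounds. The number of rounds is the \emph{adaptivity} of the algorithm.

\paragraph{The State-of-the-Art Algorithms.}
Several algorithms achieve $1-1/e-\eps$ in $O(\eps^{-2}\log n)$ rounds~\cite{BRS19,CQ19,EN19,FMZ19}. Chen, Dey and Kuhnle~\cite{CDK21} do so with high probability, using $O(\eps^{-2}\log(n/\eps))$ rounds and $O(n/\eps^2)$ expected queries. They also obtain a ratio close to $1/5$ in $O(\log(n/k))$ rounds.

The work closest to ours is by Cervenjak, Gan and Wirth~\cite{CGW23}. They consider Skowron's $p$-superseparable functions~\cite{Sko17}, which include coverage functions in which each point lies in at most $p$ sets. Their main theorem gives the expected ratio $1-1/e-\eps$ in $O(\eps^{-2}\log(pk/\eps))$ rounds, provided that $p$ is known. They ask whether knowledge of $p$ can be avoided.

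\paragraph{Known Lower Bounds.}
A $1/\log n$-approximation requires $\Omega(\log n/\log\log n)$ rounds~\cite{BS18}. Li, Liu and Vondr\'ak~\cite{LLV20} showed that $r$ rounds, for $r$ up to a small power of $n$, give a ratio of at most $1-1/e-\Omega(\min\{1/r,\log^2n/r^3\})$. Thus, to our knowledge, the upper and lower bounds were a factor $\log\log n$ apart even for constant $\eps$.

\paragraph{Our Research Question.}
\begin{center}
\emph{Up to a constant factor, how many rounds does a $(1-1/e-\eps)$-approximation\\ require, as a function of $p$ and $\eps$?}
\end{center}

\subsection{Our Contributions}

Throughout, $\nu>0$ is an arbitrary fixed constant, on which the constants in upper bounds may depend. For $x\ge1$ we write
\[
\LL(x)=\frac{\ln(16x)}{\ln\ln(16x)} .
\]

\paragraph{A Faster Parallel Algorithm.}
Our algorithm \textsc{Top+RT} improves both the adaptivity and the query complexity of~\cite{CGW23}, with the same expected ratio; see Table~\ref{tab}. Its adaptivity depends on neither $n$ nor $k$. A variant works without knowing $p$, which answers the question raised there. For general SMCC and constant $\eps$, it gives $O(\log n/\log\log n)$ rounds and $O(n)$ expected queries simultaneously.

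\begin{table}[ht]
\caption{Algorithms with ratio $1-1/e-\eps$. The ratios in the first and third rows hold with high probability, and the others hold in expectation.}\label{tab}
\centering\smallskip
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||c|c|}
\hline
\textbf{Algorithm} & \textbf{Adaptivity} & \textbf{Expected queries}\\ \hline\hline
general \cite{CDK21} & $O(\eps^{-2}\log(n/\eps))$ & $O(n/\eps^2)$\\ \hline
$p$-supersep.\ \cite{CGW23} & $O(\eps^{-2}\log(pk/\eps))$ & $O(n+pk/\eps^2+\eps^{-2}\log(pk/\eps))$\\ \hline
general \cite{CGW23} & $O(\eps^{-2}\log(n/\eps))$ & $O(n/\eps+\eps^{-2}\log n)$\\ \hline\hline
$p$-supersep.\ (Theorem~\ref{thm:main}) & $O(\LL(p)/\sqrt\eps+\eps^{-1-\nu})$ & $O(n+pk/\eps^{3/2})$\\ \hline
general (Theorem~\ref{thm:general}) & $O(\LL(n/k)/\sqrt\eps+\eps^{-1-\nu})$ & $O(n/\sqrt\eps)$\\ \hline
\end{tabular}
\end{table}

\paragraph{A Matching Lower Bound.}
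Theorem~\ref{thm:lower} shows that $\Omega(\LL(p)\min\{\eps^{-1/2},\LL(p)\})$ rounds are necessary for every $n\ge p$, even with $\exp(n^{1/3})$ queries. The two bounds combine as follows.

\begin{corollary}\label{cor}
Fix $0<c<2$. Let $p$ be sufficiently large, $n\ge p$, and $(\ln p)^{-c}\le\eps\le1/2$. In the worst case over $k$, the optimal adaptivity of an expected $(1-1/e-\eps)$-approximation for $p$-superseparable SMCC is
\[
\Theta\left(\frac{\log p}{\sqrt\eps\,\log\log p}\right).
\]
For general SMCC, the same holds with $n$ in place of $p$.
\end{corollary}

Indeed, $\eps^{-1/2}=O(\LL(p))$ in this range, and $\eps^{-1-\nu}=O(\LL(p)/\sqrt\eps)$ once $c(1/2+\nu)<1$. For $\eps$ much smaller than $1/\log^2p$ our bounds do not match.

\subsection{Our Techniques}

\paragraph{Reweighting.}
Earlier thresholding procedures filter a set of candidates until it is empty, and remove a constant fraction per round. We instead spend $O(1)$ rounds per threshold on average, and test the candidates against a few small random samples. The survivors have their sampling weights multiplied by a large factor. An element can survive only $D=O(\LL(n/k))$ times before it is sampled with certainty. This is Clarkson's iterative reweighting~\cite{Cla95}. Using a large multiplier to save rounds appears in the work of Assadi, Karpov and Zhang~\cite{AKZ19} on LP-type problems.

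\paragraph{A Quadratic Error Bound.}
We lower the threshold in $T$ equal steps. Roughly, an optimal element stays above the threshold for at most $D$ steps, and it exceeds the threshold by at most a $D/T$ fraction of the whole range. The greedy analysis needs only the \emph{average} excess over all thresholds, which is $O((D/T)^2)$. Hence $T\approx D/\sqrt\eps$ suffices.

\paragraph{A Chain of Layered Instances.}
The lower bound chains together $J$ copies of the layered construction of~\cite{BS18}. Each copy takes $\Omega(\LL(p))$ rounds to peel, and it stays hidden until the previous copy is peeled. An algorithm that does not finish loses $\Omega(1/J^2)$. Penalizing differences along a chain follows~\cite{LLV20}, and earlier Nesterov's lower bounds for smooth optimization~\cite{Nes04}. Our smoothing step is a variant of Vondr\'ak's~\cite{Von13}.

\subsection{Paper Structure}
Section~\ref{sec:prelim} gives preliminaries. Section~\ref{sec:alg} presents \textsc{Top+RT} and its preprocessing, and Section~\ref{sec:rt} presents its thresholding procedure. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:concl} concludes.

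\subsection{Additional Related Work}
Decreasing thresholds go back to~\cite{BV14}, and filtering against random samples to~\cite{KMVV15}. Testing elements against prefixes of a sample is in the spirit of adaptive sequencing~\cite{BRS19b}. Estimating the optimum first, to keep the number of queries linear, follows~\cite{FMZ19,CDK21}. In the different model of multi-pass streaming, Hajiaghayi, Mittal and Monemizadeh~\cite{HMM26} recently showed that $\Theta(1/\eps)$ passes are optimal for the ratio $1-1/e-\eps$. Their lower bound also sums quadratic losses over many levels.

\section{Preliminaries}\label{sec:prelim}

We write $f(x)=f(\{x\})$ and $f(Q\mid S)=f(Q\cup S)-f(S)$. The function $f$ is \emph{monotone} if these marginal gains are non-negative. It is \emph{submodular} if $f(x\mid S)\ge f(x\mid S')$ whenever $S\subseteq S'$ and $x\notin S'$. Let $\OPT(A)=\max\{f(S):S\subseteq A,\ |S|\le k\}$ and $\OPT=\OPT(\cN)$, where $1\le k\le n$. We fix an order on $\cN$, and let $Q_{<x}$ be the set of elements of $Q$ that precede $x$. We write $z^+=\max\{z,0\}$.

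The function $\LL$ is increasing, and for $x,y\ge1$ it satisfies
\begin{equation}\label{eq:L}
\LL(x)\ge\sqrt{\ln(16x)},\qquad \LL(x^3y)\le3\LL(x)+\ln y .
\end{equation}

\subsection{$p$-Superseparable Functions}

\begin{definition}[\cite{Sko17}]
For $p\ge1$, the function $f$ is \emph{$p$-superseparable} if $\sum_{x\in\cN}\bigl(f(x)-f(x\mid S)\bigr)\le pf(S)$ for all $S\subseteq\cN$.
\end{definition}

Every monotone function is $n$-superseparable. If $f(\varnothing)>0$, then taking $S=\varnothing$ forces $p\ge n$. We may therefore subtract $f(\varnothing)$ and assume $f(\varnothing)=0$. All terms of the sum are non-negative, so, as observed in~\cite{CGW23},
\begin{equation}\label{eq:sep}
\sum_{x\in A}\bigl(f(x)-f(x\mid S)\bigr)\le pf(S)\qquad\text{for all }A,S\subseteq\cN .
\end{equation}

\subsection{Two Known Results}
Let $A_m$ consist of the $m$ elements with the largest values $f(x)$, with $A_m=\cN$ for $m\ge n$.

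\begin{lemma}[\cite{Sko17}; Lemma 1 of \cite{CGW23}]\label{lem:skowron}
If $f$ is $p$-superseparable, $0<\delta<1$ and $m=\lceil pk/\delta+k\rceil$, then $\OPT(A_m)\ge(1-\delta)\OPT$.
\end{lemma}

\begin{lemma}[\cite{MBKVK15}]\label{lem:sg}
On a set $A$ with $|A|\ge k$, \textsc{StochasticGreedy} returns at most $k$ elements of expected value at least $(1-1/e-\delta)\OPT(A)$. It uses $k$ rounds and $O(|A|\log(e/\delta))$ queries.
\end{lemma}

\section{Parallel Algorithm for $p$-Superseparable SMCC}\label{sec:alg}

\subsection{\textsc{Top+RT}}

\begin{theorem}\label{thm:main}
Let $f$ be $p$-superseparable and $0<\eps<1-1/e$. Then \textsc{Top+RT} (Algorithm~\ref{alg:main}) returns a set $S$ with $|S|\le k$ and $\E[f(S)]\ge(1-1/e-\eps)\OPT$. Moreover:
\begin{itemize}
\item if $p$ is given, it always uses $O(\LL(p)/\sqrt\eps+\eps^{-1-\nu})$ rounds, and it makes $O(n+pk/\eps^{3/2})$ expected queries;
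\item if $p$ is not given, the same bound on the rounds holds with probability at least $1-1/n$, and it makes $O(n/\sqrt\eps)$ expected queries.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:general}
On any instance of SMCC, Algorithm~\ref{alg:main} with $A=\cN$ achieves the expected ratio $1-1/e-\eps$. It always uses $O(\LL(n/k)/\sqrt\eps+\eps^{-1-\nu})$ rounds, and it makes $O(n/\sqrt\eps)$ expected queries.
\end{theorem}

\paragraph{Description of \textsc{Top+RT}.}
As in~\cite{CGW23}, we first select a set $A$ of top-valued elements. We then estimate $\OPT(A)$ to within a constant factor and call the thresholding procedure \textsc{RT} of Section~\ref{sec:rt}. That procedure uses $O(T(N,\delta))$ rounds, where
\begin{equation}\label{eq:T}
T(N,\delta)=2\left\lceil C\left(\LL(N)/\sqrt\delta+\delta^{-1-\nu}\right)\right\rceil
\end{equation}
and $C\ge1$ is a sufficiently large constant depending on $\nu$.

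\begin{algorithm}[ht]
\caption{\textsc{Top+RT}$(k,\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\State $\delta\gets\eps/10$,\quad $A\gets\textsc{TopSet}(k,\delta)$,\quad $N\gets\lceil|A|/k\rceil$
\If{$|A|\le k$} \Return $A$ \EndIf
\If{$k<T(N,\delta)$} \Return $\textsc{StochasticGreedy}(A,k,\delta)$ \EndIf
\State $\Gamma\gets$ the largest output of $\lceil3\ln(1/\delta)\rceil$ independent parallel runs of $\textsc{Estimate}(A,k)$
\State \Return $\textsc{RT}(A,N,k,44\Gamma,\delta)$
\end{algorithmic}
\end{algorithm}

The two preprocessing steps have the following guarantees.

\begin{lemma}\label{lem:top}
Let $f$ be $p$-superseparable. In $O(1)$ rounds and $O(n)$ queries, \textsc{TopSet} returns a set $A$ with $\OPT(A)\ge(1-2\delta)\OPT$. If $p$ is given, then $|A|=O(pk/\delta)$. Otherwise, $|A|\le16p^3k/\delta^2$ with probability at least $1-1/n$.
\end{lemma}

\begin{lemma}\label{lem:est}
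Let $m=|A|>k$, $N=\lceil m/k\rceil$ and $k\ge T(N,1/10)$. In $O(\LL(N))$ rounds and $O(m)$ expected queries, \textsc{Estimate} returns a number $\Gamma\le\OPT(A)$. With probability at least $1/3$, we have $\Gamma\ge\OPT(A)/22$.
\end{lemma}

\paragraph{Deriving Theorems~\ref{thm:main} and~\ref{thm:general}.}
Condition on $A$, and let $m=|A|$ and $T=T(N,\delta)$. The case $m\le k$ is trivial, and Lemma~\ref{lem:sg} handles $k<T$.

Otherwise, with probability at least $1-\delta$, we have $2\OPT(A)\le44\Gamma\le44\OPT(A)$. Theorem~\ref{thm:rt} then gives $\E[f(S)]\ge(1-1/e-2\delta)\OPT(A)$, in $O(T)$ rounds. The expected number of queries is $O(m/\sqrt\delta+T\log T)$. This is $O(m/\sqrt\delta)$, because $T\le k$ and $\log T=O(N+\log(1/\delta))$.

Taking $A=\cN$ proves Theorem~\ref{thm:general}. Theorem~\ref{thm:main} follows from Lemma~\ref{lem:top}, since $N=O(p^3/\delta^2)$ implies $\LL(N)=O(\LL(p)+\log(1/\delta))$ by~\eqref{eq:L}. \qed

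\subsection{Analysis of \textsc{TopSet}}

If $p$ is given, \textsc{TopSet} returns the set from Lemma~\ref{lem:skowron}. Otherwise it searches for a certificate that a random sample of top-valued elements has little overlap. That such a sample retains its value is the idea behind Lemma~4 of~\cite{CGW23}.

\begin{proof}[Proof of Lemma~\ref{lem:top}]
Suppose that $p$ is not given. Query all singletons, and then $V=f(A_k)$. Let $W=\sum_{x\in A_k}f(x)$. Inequality~\eqref{eq:sep} with $A=S=A_k$ gives $V\le\OPT\le W\le pV$. If $V=0$, return $A_k$. Otherwise put
\[
\theta=\delta V/k,\qquad b=k\lceil W/(\delta V)\rceil .
\]
Then $k\le b\le2pk/\delta$ and $\OPT\le b\theta$.

For each $m\in\{k,2k,4k,\dots\}$ with $m<n$, let $v_m$ be the $m$th largest singleton value, and run $\lceil\log_2n\rceil$ independent trials. A trial draws $y_1,\dots,y_b$ independently and uniformly from $A_m$. It \emph{succeeds} if $Y=\{y_1,\dots,y_b\}$ satisfies $f(Y)\ge b(v_m-\theta)$. Return $A_m$ for the smallest $m$ with a successful trial, or $\cN$ if there is none. All trials together take one round and $O(\log^2n)$ queries.

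\emph{Value.} Suppose that a trial for $m$ succeeds. Let $O$ be an optimal solution, $O'=O\cap A_m$ and $j=|O\setminus A_m|$. Then $f(O')\ge\OPT-jv_m$. Add to $O'$ the draws in $j$ uniformly chosen positions of the $b$. By submodularity, the expected gain is at least
\[
\frac jb\,f(Y\mid O')\ge\frac jb\bigl(f(Y)-\OPT\bigr)\ge j(v_m-2\theta).
\]
Hence $\OPT(A_m)\ge\OPT-2k\theta\ge(1-2\delta)\OPT$.

\emph{Size.} A trial fails only if the non-negative quantity $\sum_if(y_i)-f(Y)$ exceeds $b\theta$. Every prefix of the draws has value at most $(b/k)\OPT$. By~\eqref{eq:sep}, this quantity therefore has expectation at most $b\cdot(p/m)(b/k)\OPT$. By Markov's inequality, the trial fails with probability at most
\[
\frac{pb\,\OPT}{mk\theta}\le\frac{pb^2}{mk}\le\frac{4p^3k}{\delta^2m}.
\]
Take the first $m=2^ik$ with $m\ge8p^3k/\delta^2$. Either $m\ge n$, or all its trials fail with probability at most $1/n$.
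\end{proof}

\subsection{Analysis of \textsc{Estimate}}

Trying all guesses for $\OPT(A)$ would multiply the number of queries by $\log N$, so we first shrink the ground set. The symmetry argument below is a form of the sampling lemma of~\cite{GW01}.

\begin{lemma}\label{lem:sparse}
Let $X\subseteq\cN$, and let $g\le k$ be a positive integer. In $O(g)$ rounds and $O(gk+|X|)$ queries, we can compute $X'\subseteq X$ and $\Gamma'\le\OPT(X)$ such that $\OPT(X)\le9\Gamma'+\OPT(X')$ and $\E|X'|\le4|X|/g$.
\end{lemma}

\begin{proof}
Assume $X\ne\varnothing$. Let $\sigma=\lceil k/g\rceil\le2k/g$ and $h=\lceil k/\sigma\rceil\le g$. Start from $S=\varnothing$, and do the following in rounds $j=1,\dots,h$.
\begin{enumerate}
\item Draw $y_1,\dots,y_k$ independently and uniformly from $X$, and let $P_j=S\cup\{y_1,\dots,y_k\}$.
\item Compute $d_i=f(y_i\mid S\cup\{y_1,\dots,y_{i-1}\})$ for all $i$, and let $\tau_j$ be the $\sigma$th largest of these.
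\item Add to $S$ the $\sigma$ draws with the largest $d_i$. This gains at least $\sigma\tau_j$.
\end{enumerate}

Let $X_j=\{x\in X:f(x\mid P_j)>\tau_j\}$. To bound its size, imagine an extra draw $y_{k+1}$ in round $j$. Let $c_i$ be the gain of $y_i$ with respect to $S$ and the other $k$ draws. The $c_i$ are exchangeable, and $c_i\le d_i$ for $i\le k$. If $y_{k+1}\in X_j$, then fewer than $\sigma$ other indices $i$ have $c_i\ge c_{k+1}$. At most $\sigma$ of the $k+1$ indices can have this property. So $\E|X_j|\le\sigma|X|/k\le2|X|/g$.

At the end, $|S|\le2k$ and $f(S)\ge(k/h)\sum_j\tau_j$. Thus at least half of the indices $j$ satisfy $k\tau_j\le2f(S)$. Choose one of them uniformly, and output $X'=X_j$ and $\Gamma'=f(S\cup P_j)/3$. Then $\E|X'|\le4|X|/g$, and $\Gamma'\le\OPT(X)$ because $|S\cup P_j|\le3k$. Finally,
\[
\OPT(X)\le f(P_j)+k\tau_j+\OPT(X')\le9\Gamma'+\OPT(X'). \qedhere
\]
\end{proof}

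\begin{proof}[Proof of Lemma~\ref{lem:est}]
Let $g=\lceil\sqrt{\ln(16N)}\rceil$. By~\eqref{eq:L}, $g\le k$ and $g=O(\LL(N))$. Apply Lemma~\ref{lem:sparse} to $A$, and again to its output. This gives $\Gamma_1,\Gamma_2\le\OPT(A)$ and $X\subseteq A$ with
\[
\OPT(A)\le9\Gamma_1+9\Gamma_2+\OPT(X),\qquad \E|X|\le16m/\ln(16N).
\]

If $f(X)=0$, let $\Gamma_3=0$. Otherwise, run $\textsc{RT}(X,N,k,U,1/10)$ in parallel for all $U=2^{j+1}f(X)/N$ with $0\le j\le\lceil\log_2N\rceil$, and let $\Gamma_3$ be the best value found. Since $f(X)/N\le\OPT(X)\le f(X)$, one guess lies in $[2\OPT(X),4\OPT(X)]$. By Theorem~\ref{thm:rt}, its run has expected value at least $\OPT(X)/2$. Hence $\Gamma_3\ge\OPT(X)/4$ with probability at least $1/3$.

Return $\Gamma=\max\{\Gamma_1,\Gamma_2,\Gamma_3\}$. This takes $O(\LL(N))$ rounds. The expected number of queries is $O(gk+m+\E|X|\log N+\operatorname{polylog}N)=O(m)$.
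\end{proof}

\section{Parallel Thresholding Procedure for SMCC}\label{sec:rt}

This section presents \textsc{ReweightedThreshold} (\textsc{RT}), which does not use superseparability.

\begin{theorem}\label{thm:rt}
Let $1\le m=|A|\le Nk$, $0<\delta\le1/10$, $U\ge0$ and $k\ge T=T(N,\delta)$. Then \textsc{RT} (Algorithm~\ref{alg:rt}) returns $S\subseteq A$ with $|S|\le k$, and:
\begin{itemize}
\item it always uses $O(T)$ rounds;
\item it makes $O(m/\sqrt\delta+T\log T)$ expected queries;
\item if $2\OPT(A)\le U\le44\OPT(A)$, then $\E[f(S)]\ge(1-1/e-\delta)\OPT(A)$.
\end{itemize}
\end{theorem}

\paragraph{Description of \textsc{RT}.}
There is one \emph{stage} for each threshold. A stage has a constant number of \emph{phases}, with increasing sampling rates, and each phase consists of \emph{passes}. A pass samples some candidates, adds the good sampled ones to $S$, and discards the candidates whose gain is below the threshold. A phase ends with a \emph{quiet} pass, that is, one with $|G\cap R|<\sigma$. The candidates that survive the whole stage are \emph{boosted}. To save queries, an element that has never been boosted takes part in a stage only with probability $\pi$.

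\begin{algorithm}[ht]
\caption{\textsc{RT}$(A,N,k,U,\delta)$}\label{alg:rt}
\begin{algorithmic}[1]
\If{$U=0$} \Return $\varnothing$ \EndIf
\State $T\gets T(N,\delta)$,\quad $r\gets\lceil4+4/\nu\rceil$,\quad $B\gets T^{3/r}$,\quad $\sigma\gets\lceil k/T\rceil$,\quad $\pi\gets C/(T\sqrt\delta)$
\State $S\gets\varnothing$, and $w_x\gets\sigma/m$ for all $x\in A$
\For{$t=1,\dots,T-1$}\Comment{stage}
  \State $\tau_t\gets(1-t/T)\,U/k$
  \State toss for each $x\in A$ an independent coin that shows heads with probability $\pi$
  \State $X\gets\{x\in A: x\text{ has been boosted before, or its coin shows heads}\}$
  \For{$i=0,\dots,r$}\Comment{phase}
    \Repeat\Comment{pass}
      \State form $R$ by including each $x\in X$ independently with probability $q_x=\min\{1,B^iw_x\}$
      \State $G\gets\{x\in X:f(x\mid S\cup R_{<x})\ge\tau_t\}$
      \State add the elements of $G\cap R$ to $S$ in order, and \Return $S$ as soon as $|S|=k$
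      \State $X\gets G\setminus R$
    \Until{$|G\cap R|<\sigma$}
  \EndFor
  \State $w_x\gets Tw_x$ for all $x\in X$\Comment{boost}
\EndFor
\State \Return $S$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of \textsc{RT}}

Assume $U>0$. A stage is \emph{completed} if the algorithm does not return during it. Let $t^*$ be the number of completed stages. For $t\le t^*$, let $S_t$ be the solution at the end of stage $t$, and let $C_t$ be the union of the samples $R$ drawn in that stage. We write $w(X)=\sum_{x\in X}w_x$, and define $q(X)$ likewise.

\paragraph{Adaptive Complexity and Query Complexity.}
A pass takes one round and $|X|+1$ queries. Every pass that is neither quiet nor last adds at least $\sigma\ge k/T$ elements. Hence there are at most $P=(r+2)T$ passes, which proves the first item of Theorem~\ref{thm:rt}.

\begin{lemma}\label{lem:cost}
We have $\E\sum_{t\le t^*}|C_t|=O(Bk\log T)$. The expected number of queries is $O(m/\sqrt\delta+T\log T)$.
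\end{lemma}

\begin{proof}
In a pass, reveal the sampling decisions in the order of the elements. Whether $x\in G$ is determined before the decision for $x$ is revealed. Since $1-q_x/2\le e^{-q_x/2}$, induction over the elements gives
\[
\E\bigl[2^{-|G\cap R|}e^{q(G)/2}\bigr]\le1,
\]
conditionally on the history before the pass. Let $Z$ be the maximum of $q(G)$ over all quiet passes, or $0$ if there are none. Then $\E[e^{Z/2}]\le1+P2^\sigma$, so $\E[Z]=O(\sigma+\log T)$ by Jensen's inequality.

At the end of phase $i$, no element of $X$ was sampled, so each has $q_x=B^iw_x<1$. Hence $B^iw(X)\le Z$. In particular, the set boosted in any stage has weight at most $Z/T^3$ before the boost. This has two consequences.

First, $w(A)\le\sigma+Z$ at all times. So every pass has $q(X)\le\sigma+Z$ if it is in phase $0$, and $q(X)\le BZ$ otherwise. As $T\le k$, the expected total size of all samples is at most
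\[
PB(\sigma+\E[Z])=O(Bk\log T).
\]

Second, every weight is at least $\sigma/m$, so at most $mZ/(\sigma T^2)$ elements are ever boosted. This is $O(m/T)$ in expectation. Let $Y$ be the largest number of heads in a stage. Then $\E[e^Y]\le Te^{(e-1)\pi m}$, so $\E[Y]\le2\pi m+\ln T$. The expected number of queries is therefore $O(P(m/T+\pi m+\log T))=O(m/\sqrt\delta+T\log T)$.
\end{proof}

\paragraph{Exposed Elements.}
An element $x\in A$ is \emph{exposed} at a completed stage $t$ if $f(x\mid S_t\cup C_t)\ge\tau_t$. Let $n_x$ be the number of stages at which $x$ is exposed.

\begin{lemma}\label{lem:exposed}
Every $x\in A$ satisfies $\E[n_x^2]=O(\LL(N)^2+\pi^{-2})$.
\end{lemma}

\begin{proof}
Suppose that $x$ is exposed at stage $t$. Then $x\notin S_t\cup C_t$, because $\tau_t>0$. Every test in the stage is against a subset of $S_t\cup C_t$. So if $x$ starts the stage in $X$, it passes all tests and is boosted.

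Before each boost we have $w_x<1$, as otherwise $x$ would have been sampled. By~\eqref{eq:L}, $\ln T\ge\frac12\ln\ln(16N)$. So $x$ is boosted at most
\[
1+\log_T(m/\sigma)\le2+\frac{\ln N}{\ln T}\le4\LL(N)
\]
times.

Let $\xi_t$ indicate that $x$ is exposed at stage $t$ but does not start that stage in $X$. Call $x$ \emph{fresh} if it is not in $S$ and has never been boosted. Let $\psi_t$ indicate that $x$ stops being fresh during stage $t$, so that $\sum_t\psi_t\le1$.

Implement the sampling with one uniform random variable for each element and each pass of the stage. Fix the history before stage $t$, and all the randomness of stage $t$ except the coin of $x$. Suppose that tails gives $\xi_t=1$, so that $x$ is fresh. With heads, the other elements behave exactly as with tails until $x$ is sampled, since an unsampled element affects no other. Until then, and in the pass where it is sampled, $x$ passes its tests. Hence $x$ is either added to $S$ or boosted, and $\psi_t=1$.

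It follows that $\E[\xi_t]\le\E[\psi_t]/\pi$, conditionally on the history before stage $t$. Thus $\E[\sum_{t'\ge t}\xi_{t'}]\le1/\pi$, conditionally on any such history. Consequently,
\[
\E\Bigl[\Bigl(\sum_t\xi_t\Bigr)^2\Bigr]=\E\Bigl[\sum_t\xi_t\Bigl(1+2\sum_{t'>t}\xi_{t'}\Bigr)\Bigr]\le\frac3{\pi^2}.
\]
The lemma follows from $n_x\le4\LL(N)+\sum_t\xi_t$.
\end{proof}

\paragraph{Main Proof of the Approximation Factor.}
Scale $f$ so that $\OPT(A)=1$, and assume $2\le U\le44$. Let $O\subseteq A$ be optimal, and let $\lambda_t=k\tau_t=(1-t/T)U$ for $0\le t\le T$. For $o\in O$ and $t\le t^*$, define
\[
e_{o,t}=\bigl(f(o\mid S_t\cup O_{<o})-\tau_t\bigr)^+,\qquad E_t=\sum_{o\in O}e_{o,t}.
\]
The gains $f(o\mid S_t\cup O_{<o})$ sum to $f(O\mid S_t)$, so
\begin{equation}\label{eq:residual}
1-f(S_t)\le\lambda_t+E_t .
\end{equation}
We bound the average of the excess $E_t$, and then show that only this average matters.

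\begin{lemma}\label{lem:excess}
In every execution,
\[
\sum_{t=T/2}^{t^*}E_t\le\frac{2U}k\sum_{t\le t^*}|C_t|+\frac1T\sum_{o\in O}n_o^2\Bigl(\frac{2U}k+4f(o\mid O_{<o})\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $t\le t^*$. Each element of $C_t\setminus S_t$ had gain below $\tau_t$ with respect to a subset of $S_t$ together with elements sampled before it in the stage. So $f(C_t\mid S_t)\le\tau_t|C_t|$. Let $Q$ be the set of those $o\in O$ that are not exposed at $t$ and have $e_{o,t}>0$. Then
\[
\sum_{o\in Q}(e_{o,t}+\tau_t)\le f(Q\mid S_t)\le f(C_t\mid S_t)+\sum_{o\in Q}f(o\mid S_t\cup C_t)\le\tau_t|C_t|+\tau_t|Q|.
\]
Let $F_o$ be the sum of $e_{o,t}$ over the completed stages at which $o$ is not exposed. We have shown that $\sum_oF_o\le(U/k)\sum_t|C_t|$.

It remains to sum $e_{o,t}$ over the at most $n_o$ stages $t\ge T/2$ at which $o$ is exposed. If $n_o>T/4$, this sum is at most $n_of(o\mid O_{<o})\le4n_o^2f(o\mid O_{<o})/T$.

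Otherwise, consider such a stage $t$. Among the $2n_o$ stages ending with $t$, there are at least $n_o$ stages $t'$ at which $o$ is not exposed. By submodularity, each of them satisfies
\[
e_{o,t}\le e_{o,t'}+\tau_{t'}-\tau_t\le e_{o,t'}+\frac{2n_oU}{kT}.
\]
Averaging over $t'$ gives $e_{o,t}\le F_o/n_o+2n_oU/(kT)$. So the sum is at most $F_o+2n_o^2U/(kT)$. Adding the contributions of all stages and all $o$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:area}
In every execution, the output satisfies $f(S)\ge1-1/e-100\cA$, where
\[
\cA=\sum_{t=T/2}^{t^*}\int_{\lambda_{t+1}}^{\lambda_t}\bigl(1-\lambda-f(S_t)\bigr)^+\,d\lambda .
\]
\end{lemma}

\begin{proof}
Let $v$ be the value of the output, and assume $v<1-1/e$. Note that $\lambda_{T/2}\ge1$. If $\lambda_{t^*+1}\le1/4$, then
\[
\cA\ge\int_{1/4}^{1/e}(1/e-\lambda)\,d\lambda>\frac{1-1/e}{100},
\]
and the claim is trivial.

Otherwise $t^*<T-1$, so $|S|=k$. For $y\in[0,v)$, let $\Lambda(y)=\lambda_t$, where $t$ is the stage in which $f(S)$ first exceeds $y$. An element added in stage $t$ gains at least $\lambda_t/k$. Since $\Lambda(y)\ge1/4$ and $1-y\ge1/e$, we obtain
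\[
1\le\int_0^v\frac{dy}{\Lambda(y)}\le\int_0^v\frac{dy}{1-y}+4e\int_0^v\bigl(1-y-\Lambda(y)\bigr)^+dy .
\]

The last integral is the area of $\{(y,\lambda):0\le y<v,\ \Lambda(y)<\lambda<1-y\}$. For a point of this set, choose $t$ with $\lambda\in(\lambda_{t+1},\lambda_t]$. Then $t\ge T/2$, because $\lambda<1$. Also, $\Lambda(y)<\lambda_t$ means that stage $t$ was completed before $f(S)$ exceeded $y$. So $t\le t^*$ and $f(S_t)\le y<1-\lambda$. Hence the area is at most $\cA$.

We conclude that $4e\cA\ge1+\ln(1-v)\ge(1-v)-1/e$, where the last step uses $1/e\le1-v\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rt}]
Only the last item remains. By~\eqref{eq:residual}, $\cA\le(U/T)\sum_{t=T/2}^{t^*}E_t+U^2/T$. We have $|O|\le k$ and $\sum_of(o\mid O_{<o})=1$. So Lemmas~\ref{lem:cost}, \ref{lem:exposed} and~\ref{lem:excess} give
\[
\E[\cA]=O\left(\frac{B\log T}T+\frac{\LL(N)^2}{T^2}+\frac1{(\pi T)^2}\right),
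\]
with a constant that does not depend on $C$. As $4/r\le\nu/(1+\nu)$, the first term is $O(T^{4/r-1})=O(T^{-1/(1+\nu)})=O(\delta/C^{1/(1+\nu)})$. The other two terms are at most $\delta/C^2$. For large $C$ we get $100\,\E[\cA]\le\delta$, and Lemma~\ref{lem:area} completes the proof.
\end{proof}

\section{Lower Bound for $p$-Superseparable SMCC}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,p_0>0$ with the following property. For all $n\ge p\ge p_0$ and $0<\eps\le1-1/e-1/\ln p$, there is a $k$ such that every randomized algorithm that
\begin{itemize}
\item makes at most $\exp(n^{1/3})$ queries, and
\item achieves the expected ratio $1-1/e-\eps$ on all $p$-superseparable instances with these $n$ and $k$
\end{itemize}
uses at least $c_0\,\LL(p)\min\{\eps^{-1/2},\LL(p)\}$ rounds in the worst case.
\end{theorem}

Notation is local to this section. We take $p$ sufficiently large, and set
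\[
\ell=\ln p,\qquad D=\Bigl\lfloor\frac{\ell}{200\ln\ell}\Bigr\rfloor,\qquad \beta=\ell^{-3},\qquad\theta=\ell^{-9},\qquad\eta=\ell^{-10},\qquad\kappa=\ell^{-14}.
\]
Let $J\le D$ be a positive integer, and put $M=2J$ and $k=J\lceil n/(J\sqrt p)\rceil$. Then $n/\sqrt p\le k\le2n/\sqrt p$, and in particular $k\ge\sqrt n$. We first construct a continuous objective, and then turn it into a random set function.

\subsection{The Continuous Objective}

A \emph{type} is a pair $(i,j)$, with \emph{level} $0\le i\le J$ and \emph{mark} $0\le j\le\min\{i+1,J\}$. Mark $0$ means unmarked. The types $o_j=(J,j)$ for $1\le j\le J$ are \emph{planted}. A vector $\bx\ge0$ assigns a mass to each type, and $\one_a$ is the unit vector of type $a$. Let $\mathcal D$ be the set of vectors in which each planted type has mass at most $1/J$.

Let $u_i(\bx)$ be the total mass of the types of level at least $i$, and let $s=u_0$. Let $z_j(\bx)$ be $J$ times the total mass of the types with mark $j$. The \emph{links} of the chain $u_0,z_1,u_1,\dots,z_J,u_J$ are the linear forms
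\[
d_{2j-1}=z_j-u_{j-1},\qquad d_{2j}=z_j-u_j\qquad(1\le j\le J).
\]
The intended optimum is $\bx^*=\frac1J\sum_j\one_{o_j}$. It has $s(\bx^*)=1$, and all links vanish on it.

We also define nested sets of types $\cT_1\supseteq\dots\supseteq\cT_{M+1}$ by
\[
\cT_{2j-1}=\{\text{level}\ge j-1\},\qquad \cT_{2j}=\{\text{level}\ge j\text{ or mark}=j\}.
\]
Let $\mu_l(\bx)$ be the total mass on $\cT_l$. The link $d_l$ involves only types in $\cT_l$.

Let $\varphi(t)=e^{-t}+t$ and $\alpha=1/10$. For $0\le l\le M$, define
\[
H_l=\frac{e^{-s}}M\Bigl(\sum_{h=1}^l\varphi(\alpha d_h)+M-l\Bigr),\qquad H=H_M .
\]
Write $\bx=\bx'+\sum_jy_j\one_{o_j}$, where $\bx'$ has no planted mass. We plant the optimum by extending $H$ linearly in the $y_j$:
\[
H_{M+1}(\bx)=H(\bx')+\sum_{j=1}^Jy_j\,\partial_{o_j}H(\bx').
\]
Call a smooth function on $\mathcal D$ \emph{admissible} if its first partial derivatives are non-negative and all its second partial derivatives are non-positive.

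\begin{lemma}\label{lem:H}
The functions $1-H_0,\dots,1-H_{M+1}$ are admissible, and $H_{M+1}(\bx^*)=0$. If $s(\bx)\le1$ and $u_J(\bx)\le1/4$, then $H(\bx)\ge1/e+10^{-5}/J^2$.
\end{lemma}

\begin{proof}
Fix $l\le M$, and replace $d_h$ by $0$ for $h>l$. For types $a_1,\dots,a_q$, direct differentiation gives
\begin{equation}\label{eq:deriv}
(-1)^q\partial_{a_1}\!\cdots\partial_{a_q}H_l=\frac{e^{-s}}M\sum_{h=1}^M\Bigl[e^{-\alpha d_h}\prod_{i=1}^q\bigl(1+\alpha d_h(\one_{a_i})\bigr)+\alpha d_h-\alpha\sum_{i=1}^qd_h(\one_{a_i})\Bigr].
\end{equation}
Every type $a$ has $-1\le d_h(\one_a)\le J$, and $d_h(\one_a)$ is positive for at most two values of $h$. So $\frac1M\sum_hd_h(\one_a)\le1$. Also, $\vartheta e^{-t}+t\ge1+\ln\vartheta$ for all real $t$ and all $\vartheta>0$. For $q\le3$, expression~\eqref{eq:deriv} is therefore at least $e^{-s}(1+3\ln0.9-0.3)>0$. In particular, $1-H_l$ is admissible.

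Since $H(\bx+t\bx^*)=e^{-t}H(\bx)$, we have $H=-\frac1J\sum_j\partial_{o_j}H$. Hence
\[
H_{M+1}(\bx)=\sum_{j=1}^J\Bigl(\frac1J-y_j\Bigr)\bigl(-\partial_{o_j}H(\bx')\bigr).
\]
This vanishes at $\bx^*$. By the signs of~\eqref{eq:deriv} for $q\le3$, each summand is a product of two non-negative functions of disjoint variables, both with non-positive first and non-negative second partial derivatives. So $1-H_{M+1}$ is admissible.

For the last claim, note that $\varphi\ge1$. If $s<1/2$, then $H\ge e^{-1/2}$, which suffices. Otherwise,
\[
\sum_l|d_l|\ge\sum_j(d_{2j}-d_{2j-1})=s-u_J\ge\frac14 .
\]
We have $\varphi(t)\ge\varphi(|t|)$, and $\varphi$ is convex and increasing on $[0,\infty)$. Also $\varphi(t)\ge1+t^2/3$ on $[0,1]$. Thus $H\ge e^{-1}\varphi(1/(80J))\ge1/e+10^{-5}/J^2$.
\end{proof}

\paragraph{Hiding the Later Links.}
We now modify $1-H_{M+1}$ so that a link has no effect at all while its types have little mass.

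\begin{lemma}\label{lem:G}
There is an admissible function $G$ such that:
\begin{enumerate}
\item[(a)] for $1\le l\le M+1$, on the region $\mu_l\le\theta$, $G$ is a function of $s$, $d_1,\dots,d_{l-1}$ and $\mu_1,\dots,\mu_{l-1}$ alone;
\item[(b)] if $s\le\theta$, then $G=1-e^{-s}+\beta(s+1-e^{-s/2})$;
\item[(c)] $G(\bx^*)\ge1-3\beta$, and if $s\le1$ and $u_J\le\theta$, then $G\le1-1/e-10^{-5}/J^2+4\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_l=H_l-H_{l-1}$ for $1\le l\le M+1$. We have $-s\le d_h\le Js$ and $s(\bx')\ge s(\bx)-1$. So~\eqref{eq:deriv} with $q\le4$ shows that all partial derivatives of $\Delta_l$ of order at most $3$ are $O(J^4e^{-s/2})$ on $\mathcal D$.

The function $\Delta_l$ and its gradient vanish on the face $\mu_l=0$. For $l\le M$ this is because $\varphi(0)=1$ and $\varphi'(0)=0$. For $l=M+1$ it is because $-\Delta_l$ is a Taylor remainder in the $y_j$. Differentiating along the face shows that $\partial_b\Delta_l$ and its gradient also vanish there, for every $b\notin\cT_l$. By Taylor's theorem, there is $K=O(J^4)$ such that, whenever $\mu_l\le1$,
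\begin{equation}\label{eq:taylor}
|\Delta_l|\le K\mu_l^2e^{-s/2},\qquad|\partial_a\Delta_l|\le K\mu_le^{-s/2},\qquad|\partial_b\Delta_l|\le K\mu_l^2e^{-s/2}
\end{equation}
for all $a\in\cT_l$ and $b\notin\cT_l$. Note that $JK\theta=O(\ell^{-4})=o(\beta)$.

Fix a smooth non-decreasing function $\chi$ that equals $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$. Fix a smooth convex function $\zeta$ that vanishes on $(-\infty,1]$, has bounded derivative, and satisfies $\zeta''\ge6|\chi'|+9|\chi''|$. Define
\[
G=1-H_0-\sum_{l=1}^{M+1}\Bigl[\chi(\mu_l/\theta)\,\Delta_l+K\theta^2\zeta(\mu_l/\theta)\Bigr]+\beta\bigl(s+1-e^{-s/2}\bigr).
\]

If $\mu_l\le\theta$, then all terms of index at least $l$ vanish. This proves (a) and (b). If $s\le1$, then~\eqref{eq:taylor} gives $|G-(1-H_{M+1})|\le2\beta+O(JK\theta)\le3\beta$. If also $u_J=\mu_{M+1}\le\theta$, then $|H_{M+1}-H|\le\beta$. So (c) follows from Lemma~\ref{lem:H}.

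It remains to check admissibility. The numbers $\chi_l=\chi(\mu_l/\theta)$ are non-increasing in $l$. Hence $1-H_0-\sum_l\chi_l\Delta_l$ is a convex combination of the functions $1-H_l$. By Lemma~\ref{lem:H}, the terms in which no $\chi$ is differentiated, apart from those involving $\zeta$ or $\beta$, have the correct total sign. The terms in which $\chi(\mu_l/\theta)$ is differentiated vanish unless $\mu_l\le3\theta$, and then~\eqref{eq:taylor} applies.

In $\partial_aG$, these terms and the $\zeta$ terms total $O(JK\theta)$. The last summand of $G$ contributes at least $\beta$, so $\partial_aG\ge0$.

In $\partial_a\partial_bG$, consider the index $l$.
\begin{itemize}
\item If $a,b\in\cT_l$, the terms with derivatives of $\chi$ total at most $6K|\chi'|+9K|\chi''|$. The term $-K\zeta''$ outweighs them.
\item If exactly one of $a,b$ lies in $\cT_l$, there is a single such term. By the last bound in~\eqref{eq:taylor}, it is $O(K\theta e^{-s/2})$.
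\item If neither lies in $\cT_l$, there is no such term.
\end{itemize}
The sum over $l$ is at most $O(JK\theta)e^{-s/2}$. The last summand of $G$ contributes $-\beta e^{-s/2}/4$, so $\partial_a\partial_bG\le0$.
\end{proof}

\subsection{The Random Instance}

Initially, all $n$ elements are \emph{active}, unmarked and of level $0$. They then toss independent coins, each of which \emph{wins} with probability $\kappa$. There are $Q=J(D+2)$ \emph{steps}, grouped into phases $j=1,\dots,J$. Phase $j$ is as follows.
\begin{enumerate}
\item \emph{One mark step.} Every active unmarked element tosses. The winners receive mark $j$.
\item \emph{$D$ layer steps.} In each, every active element with mark $j$ tosses. The losers become inactive, and they form a \emph{layer}.
\item \emph{One level step.} Every active element tosses. The winners move to level $j$, and the losers become inactive.
\end{enumerate}

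Every element ends with a type. The layers of phase $j$ consist of elements of type $(j-1,j)$. For $S\subseteq\cN$, define $\bx(S)\in\mathcal D$ as follows. Each element of $S$ adds mass $1/k$ to its type, except that each layer contributes at most $\eta$ in total, and each planted type is capped at $1/J$. Let
\[
f(S)=\min\bigl\{1,\ G(\bx(S))+\beta|S|/k\bigr\}.
\]

We use two versions of this instance. In \emph{version I}, $G$ is the function of Lemma~\ref{lem:G}. In \emph{version II}, which serves for large $\eps$, we take $J=1$ and $G=z_1$; this is essentially the construction of~\cite{BS18}. Since $z_1=d_1+s$, version II also satisfies Lemma~\ref{lem:G}(a) for $l\ge2$.

\begin{lemma}\label{lem:valid}
In both versions, $f$ is non-negative, monotone, submodular and $p$-superseparable. Moreover, $\E[\OPT]\ge1-4\beta$.
\end{lemma}

\begin{proof}
Adding an element to $S$ raises one coordinate of $\bx(S)$, by an amount that is non-increasing in $S$. Since $G$ is admissible and $G(0)=0$, the function $G(\bx(S))$ is non-negative, monotone and submodular. Adding a non-negative modular function and truncating at $1$ preserves these properties.

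On sets of size at most $\eta k$, no cap matters. On such sets, $f$ is given by Lemma~\ref{lem:G}(b) plus $\beta|S|/k$ in version I, and it is modular in version II. So $f(v)\le2/k$ for every element $v$. Also $f(v)-f(v\mid S)\le2|S|/k^2$ whenever $v\notin S$ and $|S|\le\eta k/2$. Write $\Sigma=\sum_v(f(v)-f(v\mid S))$.
\begin{itemize}
\item If $|S|\le\eta k/2$, then $\Sigma\le4n|S|/k^2$ and $f(S)\ge\beta|S|/k$.
\item Otherwise, $\Sigma\le2n/k$ and $f(S)\ge\beta\eta/2$.
\end{itemize}
In both cases $\Sigma\le\frac{4n}{k\beta\eta}f(S)\le4\sqrt p\,\ell^{13}f(S)\le pf(S)$.

An element gets type $o_j$ with probability $(1-\kappa)^{j-1}\kappa^{J+D+1}\ge\frac12\kappa^{3D}\ge\frac12p^{-1/4}$. So each planted type has at least $2k$ elements in expectation. By a Chernoff bound, all of them have at least $k$ elements with probability at least $1-Je^{-k/4}\ge1-\beta$. In that case, taking $k/J$ elements of each planted type gives $\bx^*$, which has value at least $1-3\beta$.
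\end{proof}

\paragraph{One Step per Round.}
Call an element \emph{$t$-late} if it wins a toss in some step after step $t$. Call $S$ \emph{$t$-typical} if it contains at most $\eta k$ elements that are $t$-late.

An element that loses two consecutive tosses is inactive. So, given the outcomes of the first $t$ steps, the elements are $t$-late independently, each with probability at most $2\kappa$. We have $2\kappa k/\beta\le\eta k/2$. By a Chernoff bound, if $|S|\le k/\beta$ and $S$ is determined by the first $t$ steps, then
\begin{equation}\label{eq:typical}
\Pr[S\text{ is not $t$-typical}]\le e^{-\eta k/6}.
\end{equation}

\begin{lemma}\label{lem:step}
Let $0\le t<Q$, let step $t+1$ belong to phase $j$, and let $S$ be $t$-typical.
\begin{enumerate}
\item[(a)] If step $t+1$ is a mark or layer step, then $\mu_{2j}(\bx(S))\le\theta$. If it is a level step, then $\mu_{2j+1}(\bx(S))\le\theta$.
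\item[(b)] We have $f(S)=f_t(S)$, where $f_t$ is a set function determined by the first $t+1$ steps. This equality also holds for every set $S$ with $|S|>k/\beta$, typical or not.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every element of level at least $j$ wins the level step of phase $j$, so it is $t$-late. This settles the case of a level step. In the other case, an element with mark $j$ either lies in one of the $D$ layers of phase $j$, or wins step $t+1$ and is $t$-late. Hence $\mu_{2j}\le(D+1)\eta\le\theta$.

(b) If $|S|>k/\beta$, then $f(S)=1$, and we set $f_t(S)=1$. Otherwise, by (a) and Lemma~\ref{lem:G}(a), $G(\bx(S))$ is a fixed function of the linear forms
\[
u_0,\dots,u_{j-1},\qquad z_1,\dots,z_j,\qquad\mu_1,\dots,\mu_{2j-1},
\]
together with $u_j$ and $\mu_{2j}$ if step $t+1$ is a level step. The coefficient of each element in these forms is determined by the first $t+1$ steps.

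It remains to account for the caps. The layers formed up to step $t+1$ are determined by those steps. Every member of a later layer won the step just before that layer was formed, so it is $t$-late. Planted elements are $t$-late as well. As $S$ is $t$-typical, the caps on later layers and on planted types have no effect. We may therefore define $f_t(S)$ by evaluating the same fixed function with only the caps on the earlier layers applied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider an algorithm with expected ratio $\rho$ that uses $r<Q$ rounds, and fix its random bits. Simulate it, answering the queries of round $t+1$ with $f_t$. In this simulation, the queries of round $t+1$ are determined by the first $t$ steps, and the output $S$ is determined by the first $r$ steps.

We have $\eta k\ge\sqrt n/\ln^{10}n$. So, by~\eqref{eq:typical} and a union bound, the following holds with probability at least $1-\beta$: for each $t$, every query of round $t+1$ with size at most $k/\beta$ is $t$-typical, and $S$ is $r$-typical. On this event, Lemma~\ref{lem:step}(b) shows that the simulation coincides with the real execution.

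\emph{Case $\eps\le10^{-6}$.} Use version I with $J=\min\{D,\lfloor(10^6\eps)^{-1/2}\rfloor\}$, and suppose that $r=Q-1$. Step $Q$ is the last level step, so on the good event $u_J(\bx(S))\le\theta$. Lemma~\ref{lem:G}(c) gives
\[
\E[f(S)]\le1-1/e-10^{-5}/J^2+6\beta .
\]
Average over the random bits, and compare with Lemma~\ref{lem:valid}. Since $\beta=o(J^{-2})$, we get $\rho<1-1/e-10^{-6}/J^2\le1-1/e-\eps$. So at least $Q\ge JD=\Omega(\LL(p)\min\{\eps^{-1/2},\LL(p)\})$ rounds are needed.

\emph{Case $\eps>10^{-6}$.} Use version II, and suppose that $r=D$. Step $D+1$ is a layer step, so on the good event $z_1(\bx(S))\le\mu_2(\bx(S))\le\theta$. Hence $\E[f(S)]\le\theta+2\beta$, and $\rho\le4\beta<1/\ln p\le1-1/e-\eps$. So more than $D=\Omega(\LL(p)/\sqrt\eps)$ rounds are needed.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have determined the adaptive complexity of $p$-superseparable SMCC, and hence of general SMCC, up to a constant factor for $\eps\ge(\log p)^{-c}$ with $c<2$. The optimal bound is attained with $O(n/\sqrt\eps)$ expected queries and, with high probability, without knowledge of $p$.

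Our bounds do not match for much smaller $\eps$. For general SMCC with $\eps$ a small inverse power of $n$, the exponent of $1/\eps$ now lies between $1/3$~\cite{LLV20} and $1$, and its value remains open. We have not optimized constants or tested the algorithm in practice. It would also be interesting to know whether reweighting saves rounds under matroid constraints.

\begin{thebibliography}{99}\small

\bibitem{AKZ19} S. Assadi, N. Karpov, Q. Zhang. Distributed and streaming linear programming in low dimensions. PODS 2019. arXiv:1903.05617.

\bibitem{BV14} A. Badanidiyuru, J. Vondr\'ak. Fast algorithms for maximizing submodular functions. SODA 2014.

\bibitem{BRS19} E. Balkanski, A. Rubinstein, Y. Singer. An exponential speedup in parallel running time for submodular maximization without loss in approximation. SODA 2019.

\bibitem{BRS19b} E. Balkanski, A. Rubinstein, Y. Singer. An optimal approximation for submodular maximization under a matroid constraint in the adaptive complexity model. STOC 2019.

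\bibitem{BS18} E. Balkanski, Y. Singer. The adaptive complexity of maximizing a submodular function. STOC 2018.

\bibitem{CGW23} P. Cervenjak, J. Gan, A. Wirth. Fast parallel algorithms for submodular $p$-superseparable maximization. arXiv:2311.13123, 2023.

\bibitem{CQ19} C. Chekuri, K. Quanrud. Submodular function maximization in parallel via the multilinear relaxation. SODA 2019.

\bibitem{CDK21} Y. Chen, T. Dey, A. Kuhnle. Best of both worlds: practical and theoretically optimal submodular maximization in parallel. NeurIPS 2021. arXiv:2111.07917.

\bibitem{Cla95} K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM 42(2), 1995.

\bibitem{EN19} A. Ene, H. L. Nguyen. Submodular maximization with nearly-optimal approximation and adaptivity in nearly-linear time. SODA 2019.

\bibitem{FMZ19} M. Fahrbach, V. Mirrokni, M. Zadimoghaddam. Submodular maximization with nearly optimal approximation, adaptivity and query complexity. SODA 2019.

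\bibitem{GW01} B. G\"artner, E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. Discrete Comput. Geom. 25, 2001.

\bibitem{HMM26} M. Hajiaghayi, D. Mittal, M. Monemizadeh. Near-optimal streaming submodular maximization over matroids. arXiv:2612.11684, 2026.

\bibitem{KMVV15} R. Kumar, B. Moseley, S. Vassilvitskii, A. Vattani. Fast greedy algorithms in MapReduce and streaming. ACM Trans. Parallel Comput. 2(3), 2015.

\bibitem{LLV20} W. Li, P. Liu, J. Vondr\'ak. A polynomial lower bound on adaptive complexity of submodular maximization. STOC 2020. arXiv:2002.09130.

\bibitem{MBKVK15} B. Mirzasoleiman, A. Badanidiyuru, A. Karbasi, J. Vondr\'ak, A. Krause. Lazier than lazy greedy. AAAI 2015.

\bibitem{NW78} G. L. Nemhauser, L. A. Wolsey. Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res. 3(3), 1978.

\bibitem{NWF78} G. L. Nemhauser, L. A. Wolsey, M. L. Fisher. An analysis of approximations for maximizing submodular set functions I. Math. Program. 14, 1978.

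\bibitem{Nes04} Y. Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.

\bibitem{Sko17} P. Skowron. FPT approximation schemes for maximizing submodular functions. Inf. Comput. 257, 2017.

\bibitem{Von13} J. Vondr\'ak. Symmetry and approximability of submodular maximization problems. SIAM J. Comput. 42(1), 2013.

\end{thebibliography}
\end{document}
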